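# One tile simulates any subshift of finite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge2$, every subshift of finite type can be simulated by congruent copies of one unmarked tile. For $d\ge3$ the tile is a polyhedral ball, and for $d=2$ it is a possibly disconnected polyomino. Hence every dimension $d\ge2$ has a tile that admits tilings, all of which have trivial symmetry group. It also follows that it is undecidable whether congruent copies of one possibly disconnected polyomino tile the plane.

## 1. Introduction

A *tiling by $T$* is a covering of $\mathbb R^d$ by congruent copies of $T$ with disjoint interiors. Reflections are allowed.

Socolar and Taylor [ST] found a marked hexagon that tiles the plane, but never periodically. They realized its rules by shape alone, with a disconnected planar tile and with a three-dimensional ball. Their planar tilings can have threefold symmetry, and their spatial tilings can be periodic in one direction. The best later results are as follows.

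* **The plane.** The hat and the spectre [SMKG] are aperiodic topological discs. The hat still admits tilings with threefold symmetry [CGGL].
* **Higher dimensions.** Translational tiles with no fully periodic tiling exist for large $d$ [GT2] and for $d=3$ [O]. Tsiokos [T] found a polyhedral ball in $\mathbb R^3$ that is *strongly aperiodic*: none of its tilings has a symmetry of infinite order (see also [F, GS2]). For $d\ge4$ two tiles suffice [GS1], and the existence of a strongly aperiodic polyhedral monotile is listed as open in [Ka].
* **Undecidability.** Tiling by one polycube is undecidable for $d\ge3$ [DL]. In the plane, undecidability is known for two polygons [St], for one tile with matching rules [St], and for two possibly disconnected polyominoes [MU]. The case of one possibly disconnected polyomino is listed as open in [DL, Table 2]. With translations only, that case is decidable [Bh].

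A *subshift of finite type* (SFT) is a set $X\subseteq\Sigma^{\mathbb Z^d}$, with $\Sigma$ finite, defined by a list of allowed patterns on a finite window. A map is *local* if it is given by a rule of bounded range that commutes with shifts. Below, the shift by $v\in\mathbb Z^d$ acts on tilings as translation by $Nv$.

**Theorem 1.** Given $d\ge2$ and an SFT $X\subseteq\Sigma^{\mathbb Z^d}$, one can effectively construct a tile $T\subset\mathbb R^d$ and a positive diagonal matrix $N$ with the following properties.

1. For $d=2$, $T$ is a finite union of squares of a square grid. For $d\ge3$, $T$ is a rational polyhedron homeomorphic to a closed ball, and all tiles in any one tiling have the same handedness.
2. A local map sends each $x\in X$ to a tiling $\mathcal T(x)$ by $T$.
3. Every tiling by $T$ is congruent to one from which a local map reads off some $x\in X$. Every symmetry of that tiling is a translation by $Nv$, where $v$ is a period of $x$. From $\mathcal T(x)$ the map reads off $x$.

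**Corollary 2.** For every $d\ge2$ there is a tile that tiles $\mathbb R^d$ and all of whose tilings have trivial symmetry group. For $d\ge3$ it is a polyhedral ball.

**Corollary 3.** It is undecidable whether congruent copies of one given, possibly disconnected, polyomino tile the plane.

**Corollary 4.** For every $d\ge2$ there is a tile as in Theorem 1 that admits tilings but no computable tiling.

Corollary 2 settles the strongly aperiodic monotile problem for all $d\ge4$, and it excludes symmetries of finite order as well. Corollary 3 settles the open planar case of [DL] when reflections are allowed. The planar problem for connected tiles, or without reflections, is not resolved here. The tiles are very large.

**Method.** We choose a lattice $\Lambda$ and an isometry $\rho$ with $\Lambda+\rho^{-1}\Lambda=\mathbb Z^d$. The residues of $x$ and $\rho x$ modulo $\Lambda$ can then be prescribed independently. Modulo $\Lambda$, one tile in two orientations therefore behaves like two unrelated tiles.

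The bulk of the construction is symmetric under a group $K$ of order four. It forces a periodic scaffold that leaves a prescribed set uncovered (§4). A small asymmetric part must cover that set, and the four orientations available to each tile carry out the computation (§3). In §5 all this is turned into a shape.

Several ingredients are borrowed. Merging a system of tiling equations into one tile is an idea of Greenfeld and Tao [GT1]. Tiles are treated as subsets of crystallographic groups in [CGGL]. Wires are standard in hardness proofs for tiling [MR, MU]. Joining the parts of a tile in dimension at least three goes back to [ST, GK, Ki].

## 2. Groups and networks

Let $K=\{1,\sigma,\tau,\sigma\tau\}$ consist of the following matrices, for $a,b\in\{\pm1\}$. Here $\sigma$ corresponds to $(a,b)=(-1,-1)$ and $\tau$ to $(1,-1)$. Let $\rho$ be the stated permutation matrix.

| $d$ | elements of $K$ | $\rho$ |
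|---|---|---|
| $2$ | $\operatorname{diag}(a,b)$ | $(12)$ |
| $3$ | $\operatorname{diag}(a,b,ab)$ | $(123)$ |
| $4$ | $\operatorname{diag}(a,b,a,b)$ | $(12)(34)$ |
| $\ge5$ | $\operatorname{diag}(a,b,ab,1,\dots,1)$ | $(123)(4\,5\cdots d)$ |

For $d\ge5$, negate the last column of $\rho$ if necessary so that $\det\rho=1$. In all cases $\rho$ normalizes $K$ and preserves no coordinate axis. Put
$$H=\langle\rho\rangle,\qquad \Gamma=\mathbb Z^d\rtimes(K\rtimes H),\qquad \Pi=\mathbb Z^d\rtimes K .$$
We write $(t,g)$ for the isometry $x\mapsto t+gx$. For $d\ge3$, the group $\Gamma$ preserves orientation. Let $\chi:\Pi\to\mathbb Z/2$ be the homomorphism that vanishes on translations and has $\chi(\sigma)=\chi(\tau)=1$.

A *network* has finitely many *variable types* $u$ and finitely many *clause types*. A clause type is a triple of *entries* $(u,\eta)$ with $\eta\in\Pi$. A *solution* is a family of bits $y_u(\pi)$, $\pi\in\Pi$, such that for every clause type and every $\pi$, exactly one of the three bits
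$$y_u(\pi\eta)\oplus\chi(\eta)$$
equals $1$. The group $\Pi$ acts on solutions by left translation.

**Lemma 5.** From $X$ one can construct a network, and a class of solutions called *standard*, with these properties.

* Every solution has a standard $K$-image.
* If $y$ and $\pi y$ are both standard, then $\pi\in\mathbb Z^d$.
* There is a local map from standard solutions to $X$ with a local right inverse.

*Proof.* Code $\Sigma$ by strings of $b$ bits, and take variable types $0,1,\dots,b$. For every $\pi$ require:

* $y_0(\pi\mathbf e_i)=y_0(\pi)$ for each basis vector $\mathbf e_i$, and exactly one of the bits $y_0(\pi k)$, $k\in K$, is $1$;
* if $y_0(\pi)=0$, then $y_1(\pi)=\dots=y_b(\pi)=0$;
* if $y_0(\pi)=1$, then the strings at $\pi v$, for $v$ in the window of $X$, code an allowed pattern.

Then $y_0$ is the indicator of one coset of $\mathbb Z^d$. Call $y$ standard if this coset is $\mathbb Z^d$. Standard solutions of these conditions correspond exactly to points of $X$.

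It remains to express the conditions by clauses, which is a classical reduction [Sc]. Each condition is a Boolean relation among finitely many bits $y_u(\pi\eta)\oplus\chi(\eta)$. Write it in 3-CNF, using auxiliary variable types with $\eta=1$. Let $[\cdot,\cdot,\cdot]$ mean "exactly one is $1$". Then $[a,a,b]$ forces $a=0$, and $[x,x',0]$ forces $x'=\neg x$. Also, $x\vee y\vee z$ holds exactly when
$$[\neg x,a,b],\qquad[b,y,c],\qquad[c,e,\neg z]$$
hold for some $a,b,c,e$. For the right inverse, take the lexicographically first valid auxiliary values at each $\pi$. ∎

## 3. Computing with four orientations

Let $K$ act on an abelian group. A *puzzle* in that group is a triple $(A,E,R)$ of subsets, with $A$ and $E$ invariant under $K$ and $R$ finite. Points of $A$ are *pivots*. A *solution* is a map $\kappa:A\to K$ such that the sets $a+\kappa(a)R$ partition $E$.

**Proposition 6.** Let $K$ act on $\mathbb Z^2$ as on the first two coordinates of $\mathbb Z^d$. From the network one can construct finite $K$-invariant sets $A_0,E_0\subset\mathbb Z^2$ and a finite set $R\subset\mathbb Z^2\times\mathbb Z^d$ such that:

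* **(P1)** $A_0$ tiles $\mathbb Z^2$ by translations, $|A_0|>1$, and $|E_0|=|A_0||R|$.
* **(P2)** $R$ projects injectively onto $R_0\subset\mathbb Z^2$ and onto $V\subset\mathbb Z^d$. The set $V$ is $K$-invariant. Some $r\in R_0$ has $kr\notin R_0$ for all $k\ne1$.
* **(P3)** There is a local $\Pi$-equivariant map from solutions of $(A_0\times\mathbb Z^d,E_0\times\mathbb Z^d,R)$ to solutions of the network. It has a local right inverse.

The proof occupies this section. Until §3.5 we replace $\mathbb Z^2$ by $\mathbb Z^2\times\mathbb Z^2$, on which $\sigma$ acts as $-1$ and $\tau$ swaps the coordinates within each factor. A point $(p;\theta)$ has *position* $p$ and lies in *sheet* $\theta$.

### 3.1 Wires and units

Number the entries of all clause types $1,\dots,J$, so $J\ge3$. Put
$$I=\{n:3\le|n|\le4J+2\},\qquad R_0=\{((1,0);0)\}\cup\{(0;(n,0)):n\in I\}.$$
A pivot $(p;\theta)$ is *horizontal* if $\kappa\in\{1,\sigma\}$. It then covers one of the two points $(p\pm(1,0);\theta)$, and all the points $(p;\theta+(n,0))$ with $n\in I$. Otherwise it is *vertical*, and covers one of $(p\pm(0,1);\theta)$ and all $(p;\theta+(0,n))$.

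A *wire* is a path of distinct *nodes* in one sheet, with steps $(\pm2,0)$ or $(0,\pm2)$. The midpoint of each step is a pivot, called a *link*, whose intended direction is that of the step. The *shadow* of a link is the set of $8J$ points in other sheets that it covers when it has its intended direction.

The *basic unit* lies in one sheet, its *home*. Positions are given relative to its centre. It has six pivots called *gates*: the left gates
$$g_1=(-6,-6),\qquad g_2=(-4,-4),\qquad g_3=(-2,-2),$$
and the right gates $-g_j$. It has six *home wires*, namely
$$\begin{aligned}
W_1&:\ (-6,-5),(-4,-5),\\
W_2&:\ (-4,-3),(-2,-3),\\
W_3&:\ (-5,-6),(-3,-6),(-3,-4),(-1,-4),(-1,-2),
\end{aligned}$$
and their images under $\sigma\tau:(x,y)\mapsto(-y,-x)$.

Number all variable and clause types $t=1,2,\dots$. For type $t$, place a basic unit with centre $100(2t-1,2t)$. Its home is $(0,0)$ for a variable type and $(1,0)$ for a clause type. Add all $K$-images of these units. Images under $1$ and $\sigma\tau$ look like the basic unit and are called *upright*. The others are *inverted*.

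A unit *owns* the rows and columns of positions within distance $8$ of its centre. No row or column has two owners. Rows beyond all owned rows are *far*.

### 3.2 Port wires

A unit with home $\theta$ has a *port* in each sheet $\theta+(n,0)$ and $\theta+(0,n)$, $n\in I$. The port consists of six *terminals*, at the positions of the gates. Call these sheets *EW sheets* and *NS sheets* respectively.

An EW sheet has first coordinate of absolute value at least $2$, and second coordinate of absolute value at most $1$. So EW, NS and home sheets are distinct. The group $K$ acts freely on port sheets, and the EW sheets with positive first coordinate represent the orbits. We draw wires in these representative sheets and then add all $K$-images.

An *arch above* runs up one column to a far row, along that row, and down another column. An *arch below* is defined likewise. By default, *wire $j$* of a port joins its terminals $\pm g_j$ by one arch. The arch is above for upright units and below for inverted units.

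We depart from the default only in the sheets $(2i+2,0)$, $1\le i\le J$. Suppose entry $i$ is the $j$-th entry of clause type $t$, and equals $(u,\eta)$ with $\eta=(w_i,k)$. Let $C$ be the basic unit of type $t$, and let $C'$ be the $k$-image of the basic unit of type $u$. Both have a port in this sheet. Make these changes:

* Remove wire $j$ of $C$ and wire $1$ of $C'$. Join the left terminal of each to the right terminal of the other, by two nested arches above. These are the *connecting wires*.
* If $j\ge2$, draw wire $1$ of $C$ as an arch below.
* If $j=3$, draw wire $2$ of $C$ as three successive arches: above from column $-4$ to $-8$, below from $-8$ to $8$, and above from $8$ to $4$.

In each sheet, the intervals spanned by arches on the same side are nested or disjoint. Give all arches in all representative sheets far even rows whose absolute values are distinct and increase with the width of the arch. The wires in each sheet are then disjoint. After adding the $K$-images, the following hold in every EW sheet.

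* **(W1)** Each horizontal segment lies on a far row that is used by no other horizontal segment in any sheet.
* **(W2)** Each vertical segment lies in a column whose owner has a port in that sheet.
* **(W3)** Nodes in the columns $\pm2,\pm4$ of an upright unit lie on or above its diagonal $x=y$. The same holds for its columns $\pm6$ in the sheets $\theta\pm(4J+2,0)$, where $\theta$ is its home.

The last statement holds because those two sheets contain only default wires.

Let $A_0$ consist of all gates and links. Let $E_0$ consist of all nodes and all points of shadows. The group $K$ acts freely on $A_0$.

### 3.3 There is no interference

**Lemma 7.** The shadows are pairwise disjoint and contain no nodes. A link turned against its intended direction covers a point outside $E_0$.

*Proof.* Positions have the following parities.

| object | parity of position |
|---|---|
| home node | (even, odd) or (odd, even) |
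| home link | (even, even) or (odd, odd) |
| port node | (even, even) |
| horizontal port link | (odd, even) |
| vertical port link | (even, odd) |

Take a link at position $p$. Its shadow, and the $8J$ points it would cover instead if turned, all have position $p$. So only nodes and links at position $p$ matter. By symmetry we may assume that the link is horizontal and, if it is a home link, that its unit is upright.

*A home link, in sheet $\theta$.* No other link has position $p$. If $p$ is (odd, odd), no node has position $p$ either, and we are done. Otherwise its relative position is $(-4,-6)$ or $(-2,-4)$. Its shadow lies in EW sheets and misses the nodes by (W3). If turned, the link would cover $(p;\theta+(0,4J+2))$. The map $\sigma\tau$ sends this point to relative position $(6,4)$ or $(4,2)$ of an upright unit, in one of the two extreme sheets named in (W3). So the point is not a node.

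*A port link in an EW sheet.* By (W1) and parity, no node and no other link has position $p$.

*A port link in an NS sheet.* Let $\theta$ be the home of the owner of its row. By the $\tau$-image of (W2), the links at position $p$ lie in sheets $\theta+(0,n)$, for distinct $n\in I$. Their shadows lie in the sheets $\theta+(n',n)$, $n'\in I$. These sheets are all different, and none is a home sheet. Nodes at position $p$ occur only in home sheets. If turned, our link would cover a point in sheet $\theta+(0,2n)$, which is neither a home sheet nor one of these shadow sheets. ∎

Each unit has six home wires and $16J$ ports, so there are $6+48J=6|R_0|$ wires per unit. Each wire has one more node than it has links. Lemma 7 therefore gives $|E_0|=|A_0||R_0|$.

### 3.4 The solutions

Call the additional coordinate in $\mathbb Z^d$ the *level*. Choose $v_3,\dots,v_{2J+2}\in\mathbb Z^d$ with
$$v_{2i+1}-v_{2i+2}=w_i\qquad(1\le i\le J)$$
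and with all $8J$ vectors $kv_n$, $k\in K$, distinct. For example, take $v_{2i+2}=iM(\mathbf e_1+\mathbf e_2)$ with $M$ large. Set $v_{n+2J}=\tau v_n$ for $3\le n\le2J+2$, and then $v_{-n}=\sigma v_n$.

Form $R$ by giving $(0;(n,0))$ the level $v_n$ and giving $r=((1,0);0)$ the level $0$. Then (P2) holds.

We now determine all solutions. By Lemma 7 every link has its intended direction, so the links cover all shadows at all levels. Each link also covers one of its two adjacent nodes. Thus a wire at a given level is covered correctly only if the gates cover exactly one of its nodes, exactly once. In that case there is a unique way to set its links.

Each gate must cover a home node adjacent to it. Every left gate reaches $W_3$ if it is horizontal. If vertical, $g_1$ reaches $W_1$, $g_3$ reaches $W_2$, and $g_2$ reaches either. So exactly one left gate is horizontal, and each of the three choices extends uniquely. By symmetry, exactly one right gate is vertical.

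A port wire joining $\pm g_j$ says that exactly one of these two gates is horizontal. Every unit has such a wire for every $j$. Hence each unit at each level has exactly three *states*, and only the connecting wires impose further conditions.

Index the units of type $t$, at all levels, as $\pi t$ with $\pi\in\Pi$. Say that $\pi t$ has state $j'$ if, after applying $\pi^{-1}$, its horizontal left gate is $g_{j'}$. Checking the four elements of $K$, the gate of $\pi t$ at relative position $g_j$ is then horizontal exactly when
$$\mathbf 1_{j=j'}\oplus\chi(\pi)=1 .$$

The connecting wires for entry $i$ at level $v$ are reached from $C$ at level $v-v_{2i+1}$, and from $C'$ at level $v-v_{2i+2}$. They say that gate $g_j$ of the former and gate $g_1$ of the latter have the same direction. Put $y_u(\pi)=1$ when $\pi u$ has state $1$, and $y_u(\pi)=0$ otherwise. These wires and their $K$-images then say precisely that
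$$\pi t\text{ has state }j\iff y_u(\pi\eta)\oplus\chi(\eta)=1 .$$
Such states for the clause units exist exactly when $y$ solves the network. For the right inverse, represent the bit $0$ by state $2$. This proves (P3).

### 3.5 Flattening and padding

Send $(p;\theta)$ to $(x+y,x-y)$, where $(x,y)=p+M'\theta$. This is a $K$-equivariant homomorphism to $\mathbb Z^2$. For large $M'$ it is injective on $A_0\cup E_0\cup(A_0+KR_0)\cup KR_0$, so it preserves everything proved above. It remains to make $A_0$ tile $\mathbb Z^2$.

Choose an odd $\ell$ such that $A_0$ injects modulo $\ell$. For $z\in(\mathbb Z/\ell)^2$, let $\epsilon(z)\in(\mathbb Z/2)^2$ be the parity of the point of $A_0$ in class $z$. If there is no such point, let $\epsilon(z)=(1,1)$. Put
$$\mathcal A=\{x\in(\mathbb Z/4\ell)^2:\ x\bmod2=\epsilon(x\bmod\ell)\}.$$
This set is $K$-invariant. The action on it is free: over classes of $A_0$ because it is free on $A_0$, and elsewhere because both coordinates are odd.

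Extend $A_0$ to a $K$-invariant set of representatives of $\mathcal A$. The result tiles $\mathbb Z^2$ by the translations $\ell\{0,1\}^2+4\ell\mathbb Z^2$.

Choose the new pivots $a$ so far apart that the sets $a+KR_0$ are pairwise disjoint and miss the old $E_0\cup(A_0+KR_0)$. For each new orbit $Ka$, add the four sets $k(a+R_0)$ to $E_0$. This forces $\kappa(ka)=k$ at every level and affects nothing else. Proposition 6 follows. ∎

## 4. Tiling equations in Γ

Say that $C\subseteq\Gamma$ *solves* a finite set $F\subset\Gamma$ if every element of $\Gamma$ is uniquely $cf$ with $c\in C$ and $f\in F$. We convert the puzzle into finitely many such equations.

### 4.1 Coprime lattices

Regard $\mathbb Z^2$ as a subgroup of $\mathbb Z^d$, and put $q=|A_0|$. Choose large pairwise coprime integers $N_1,\dots,N_d$ with $(q+1)\mid N_1$. Put
$$N=\operatorname{diag}(N_i),\qquad\Lambda=N\mathbb Z^d,\qquad Q=\mathbb Z^d/\Lambda,\qquad m=|Q|/(q+1).$$
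The lattice $\Lambda$ is $K$-invariant. Since $\rho$ preserves no axis,
$$\Lambda+\rho^{-1}\Lambda=\mathbb Z^d.\tag{1}$$
We take the $N_i$ so large that:

* $A_0\cup E_0\cup(A_0+KR_0)\cup KR_0$ injects into $Q$, the set $V$ injects modulo $\rho^{-1}\Lambda$, and $m>q+|R|$;
* **(Slack)** $Q$ contains at least $m+2q+|E_0|$ disjoint translates of $-A_0$.

Slack holds for large $N_i$ because, by (P1), a box of sides $N_i$ contains $(1-o(1))|Q|/q$ disjoint translates.

By the Chinese remainder theorem there is a diagonal integer matrix $U$ with $Ux\equiv x\pmod\Lambda$ and $Ux\in\rho^{-1}\Lambda$ for all $x$. The homomorphism $\phi(x,v)=Ux+Nv$ commutes with $K$. Put
$$A=A_0+\Lambda,\qquad E=E_0+\Lambda,\qquad\hat R=\phi(R).$$
For each $x$, the map $\phi$ sends $\{x\}\times\mathbb Z^d$ bijectively to $x+\Lambda$. So it identifies the puzzle of Proposition 6 with $(A,E,\hat R)$, and the action of $\Pi$ with that of $\Lambda\rtimes K$.

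Next put $E'=\rho\hat R+\Lambda=\rho NV+\Lambda$. This set is $K$-invariant. It consists of exactly $|R|$ cosets of $\Lambda$, because $N$ is invertible modulo $\rho^{-1}\Lambda$. Thus $(\Lambda,E',\rho\hat R)$ is a second puzzle, and $\kappa'\equiv1$ solves it.

Call $C\subset\Gamma$ *normal* if
$$C=\{(a,\kappa(a)):a\in A\}\cup\{(x,\kappa'(x)\rho):x\in\Lambda\}$$
for solutions $\kappa,\kappa'$ of the two puzzles.

**Proposition 8.** One can construct finite nonempty sets $F_1,\dots,F_L\subset\Gamma$ whose common solutions are exactly the sets $\gamma C$ with $\gamma\in\Gamma$ and $C$ normal. Moreover, some $f_*\in F_1$ satisfies $Kf_*\cap F_1=\{f_*\}$.

### 4.2 Probes

Identify $\Gamma/K$ with $\mathbb Z^d\times H$. Every normal set maps bijectively onto
$$D=(A\times\{1\})\cup(\Lambda\times\{\rho\}).$$
The $\Gamma$-translates of $D$ are the sets
$$D_{t,h}=\big((t+hA)\times\{h\}\big)\cup\big((t+h\Lambda)\times\{h\rho\}\big),\qquad h\in H,\quad t\in Q_h:=\mathbb Z^d/h\Lambda .$$
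Since $q>1$, these are distinct, and the stabilizer of $D$ is $\Lambda\rtimes K$.

A *probe* is a finite set $S\subset\Gamma/K$ that meets each $D_{t,h}$ exactly once. Write $S=\bigcup_h S_h\times\{h\}$. The condition says that, for every $h$, the sets $s-hA_0$ with $s\in S_h$, together with the points of $S_{h\rho}$, partition $Q_h$.

Probes can be built as follows. Call $\alpha\subset Q_h$ *admissible* if $|\alpha|=m$ and the sets $x-hA_0$, $x\in\alpha$, are disjoint. Choose an admissible $\alpha_h$ independently for each $h$, and put
$$\beta_{h\rho}=Q_h\setminus(\alpha_h-hA_0).$$
Then $|\beta_{h\rho}|=|Q|-qm=m$. Pair the elements of $\alpha_h\subset Q_h$ with those of $\beta_h\subset Q_{h\rho^{-1}}$ in any way. By (1), each pair is the pair of residues of some point of $\mathbb Z^d$. Take one such point for each pair to form $S_h$. The result is a probe.

Slack has two consequences. First, any two elements of $Q_h$ lie in $\beta_{h\rho}$ for some admissible $\alpha_h$. Second, for any $x,x'\in Q_h$ there is a set $\alpha$ of size $m-1$ such that $\alpha\cup\{x\}$ and $\alpha\cup\{x'\}$ are both admissible. In each case, discard the at most $2q$ translates that are in the way.

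**Lemma 9.** There is a computable finite list of probes with the following property. If $c:\Gamma/K\to\mathbb Z_{\ge0}$ satisfies $\sum_{s\in S}c(\gamma s)=1$ for all $\gamma\in\Gamma$ and all listed $S$, then $c$ is the indicator of some $D_{t,h}$.

*Proof.* Let $\Lambda_*=|Q|\mathbb Z^d$. Every $D_{t,h}$ is $\Lambda_*$-periodic. So the points of a probe are distinct modulo $\Lambda_*$, and each may be moved by any vector of $\Lambda_*$. Up to such moves there are finitely many probes. List one of each. For one point of one listed probe, also list the $d$ probes obtained by moving that point by $|Q|\mathbf e_i$.

Subtracting equations shows that $c$ is $\Lambda_*$-periodic. Hence $\sum_{s\in S}c(s)=1$ for *every* probe $S$.

In the construction above, any pair of residues can occur, and the point realizing it is arbitrary. So on $\mathbb Z^d\times\{h\}$ the function $c$ has the form $c_h(x,y)$, where $x\in Q_h$ and $y\in Q_{h\rho^{-1}}$ are the two residues.

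Exchanging two partners in the pairing gives
$$c_h(x,y)-c_h(x,y')=c_h(x'',y)-c_h(x'',y')$$
for all $y,y'$, whenever $x$ and $x''$ lie in a common admissible set. Any two elements $x,x'$ have a common such $x''$. So the left side is independent of $x$. Therefore
$$c_h(x,y)=a_h(x)+b_h(y),$$
and normalizing $\min b_h=0$ makes both functions nonnegative and integer valued.

For all admissible choices we now have
$$1=\sum_{h\in H}\Big(\sum_{x\in\alpha_h}a_h(x)+\sum_{y\in\beta_{h\rho}}b_{h\rho}(y)\Big).$$
The $h$-th summand depends only on $\alpha_h$, so it is constant. One of these constants is $1$ and the others are $0$. Where the constant is $0$, both $a_h$ and $b_{h\rho}$ vanish.

For the remaining $h$, write $a=a_h$ and $b=b_{h\rho}$, and let $|a|,|b|$ be their sums over $Q_h$. Put
$$\delta(x)=a(x)-\sum_{y\in x-hA_0}b(y).$$
Then $|b|+\sum_{x\in\alpha}\delta(x)=1$ for every admissible $\alpha$. By the second consequence of Slack, $\delta$ is a constant integer, and $m\delta=1-|b|$. Summing the definition of $\delta$ over $Q_h$ gives
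$$|a|-q|b|=(q+1)(1-|b|),$$
that is, $|a|+|b|=q+1$. So $|m\delta|\le q<m$, which forces $\delta=0$ and $|b|=1$. Thus $b$ is the indicator of one point $t$, and $a$ is the indicator of $t+hA_0$. ∎

### 4.3 Proof of Proposition 8

For finite $S\subset\Gamma/K$, put $F_S=\{f\in\Gamma:f^{-1}K\in S\}$. Note that $KF_S=F_S$. Given $C\subseteq\Gamma$, let $c(\gamma K)=|C\cap\gamma K|$. The number of representations of $\gamma$ in $CF_S$ is $\sum_{s\in S}c(\gamma s)$.

Let $F_2,\dots,F_L$ be the sets $F_S$ for the probes of Lemma 9. Their common solutions are exactly the sets that map bijectively onto a translate of $D$. It remains to enforce the two puzzles when that translate is $D$ itself.

Put $\mathcal E=(E\times\{1\})\cup(E'\times\{\rho\})$. Define $M_h\subset Q_h$ by
$$M_1=-E,\qquad M_{\rho^{-1}}=-\rho^{-1}E',\qquad M_h=\varnothing\ \text{ otherwise}.$$
If $\gamma^{-1}D=D_{t,h}$, then $\gamma K\in\mathcal E$ exactly when $t\in M_h$.

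Repeat the construction of probes with three changes:

* take $|\alpha_1|=m-|R|$, keeping $|\alpha_h|=m$ for $h\ne1$;
* make $\alpha_h-hA_0$ avoid $M_h$, as Slack permits;
* remove $M_h$ from $\beta_{h\rho}$.

The sizes still match. Indeed $|M_1|=q|R|$ and $|M_{\rho^{-1}}|=|R|$, so $|\beta_1|=m-|R|$ and $|\beta_h|=m$ for $h\ne1$. We obtain a set $S_*$ with
$$|S_*\cap\gamma^{-1}D|=1-\mathbf 1_{\mathcal E}(\gamma K)\qquad(\gamma\in\Gamma).$$
Choose its points so far from the origin that the union
$$F_1=F_{S_*}\cup(\hat R\times K)$$
is disjoint.

Suppose $C$ maps bijectively onto $D$. Then $CF_{S_*}$ covers $\gamma$ once if $\gamma K\notin\mathcal E$, and not at all otherwise. So $C$ solves $F_1$ exactly when the sets $(x+g\hat R)\times\{gK\}$, for $(x,g)\in C$, partition $\mathcal E$. This says that $C$ is normal.

Finally, take $f_*=(\hat r,1)$, where $\hat r\in\hat R$ comes from the point $r$ of (P2). ∎

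## 5. From equations to a shape

**Proposition 10.** One can construct a tile $T$, of the form stated in Theorem 1, with the following property. For a set $C$ of isometries, $(cT)_{c\in C}$ is a tiling if and only if $C=\psi C'$, where $\psi$ is an isometry and $C'\subset\Gamma$ solves $F_1,\dots,F_L$.

We may add an equation $F_0=F_S$, for any probe $S$, without changing the common solutions. We cut $\mathbb R^d$ into $\Gamma$-orbits of *pieces* $P$, which form the *model tiling*. We assign an equation $F$ to each orbit representative $P$, using every equation, and let $T$ be the union of the sets $fP$ with $f\in F$.

A subset of $\Gamma$ then gives a tiling by $T$ exactly when it solves every equation. The remaining work is to force all tilings to follow the model and, for $d\ge3$, to make $T$ a ball.

### 5.1 The plane

Here $\Gamma$ is generated by the reflections $\rho,\mu_1,\mu_2$ in the sides of the triangle $0\le y\le x\le\frac12$. In the construction of probes take $\alpha_\rho=\rho\alpha_1$. Then $\beta_1=\rho\beta_\rho$, so we may take $S_\rho=\rho S_1$. The resulting $F_0=F_S$ satisfies $F_0\rho=F_0$. Add also the equations $F_{L+1}=F_0\mu_1$ and $F_{L+2}=F_0\mu_2$, which are equivalent to $F_0$.

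In the interior of the triangle, choose disjoint small L-shaped polyominoes $P_1,\dots,P_{L+2}$ on a fine $\Gamma$-invariant grid. Give them unequal arms, so that they have no symmetries. Give them distinct areas whose ratios are all less than $2$. Let the *frame* $P_0$ be $[0,\frac12]^2$ with the interiors of all $P_i$ and $\rho P_i$ removed. We make the $P_i$ smaller in area than the frame. Put
$$T=\bigcup_{i=0}^{L+2}F_iP_i .$$
The frame is $\rho$-invariant and $F_0\rho=F_0$. So a subset of $\Gamma$ uses each model frame exactly once if and only if it solves $F_0$.

Take any tiling $(cT)_{c\in C}$ and cut its tiles into their pieces. Call $\psi$ a *frame placement* if $\psi\in CF_0$. The hole $\psi P_i$ must be filled by whole pieces, since pieces have connected interiors. By area, it is filled by one copy of $P_i$. Since $P_i$ has no symmetry, $\psi\in CF_i$.

Taking $i=L+1$ and $i=L+2$ shows that $\psi\mu_1$ and $\psi\mu_2$ are frame placements. So is $\psi\rho$. Hence every element of $\psi\Gamma$ is a frame placement, and the $\psi$-image of the whole model tiling is present. There is no room for other pieces. Thus $\psi^{-1}C\subset\Gamma$, which proves Proposition 10 for $d=2$.

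### 5.2 Making a ball when d ≥ 3

We use general position and three standard facts of piecewise linear (PL) topology [RS]:

* A regular neighbourhood of a finite tree is a ball.
* Removing from a ball a regular neighbourhood of a subpolyhedron of its boundary, and taking the closure, leaves a ball.
* Two $d$-balls that meet in a $(d-1)$-ball lying in both boundaries form a ball.

**Step 1: an abstract tree.** Choose a probe $S$ with its points very far apart, and put $F_0=F_S$. We can ensure that
$$F_0F_0^{-1}\cap F_iF_i^{-1}\subseteq K\qquad(i\ge1).$$
Consider the vertices $(f,i)$ with $f\in F_i$ and $0\le i\le L$. A *contact* $(i,\gamma)$, with $i\ge1$, joins $(e,0)$ to $(e\gamma,i)$ whenever $e\in F_0$ and $e\gamma\in F_i$. If it joins $e$ to $f$, then its edges are exactly those from $ke$ to $kf$ with $k\in K$ and $kf\in F_i$.

Fix $e_0\in F_0$. For each $i\ge1$ and each coset $Kf$ meeting $F_i$, choose a representative $f\in F_i$ and take the contact $(i,e_0^{-1}f)$. This attaches every vertex with $i\ge1$ to exactly one vertex with $i=0$. In particular it attaches $(f_*,1)$ to $(e_0,0)$.

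For each $e\in F_0\setminus\{e_0\}$, take also the contact $(1,e^{-1}f_*)$. Since $Kf_*\cap F_1=\{f_*\}$, it adds exactly one edge. The resulting graph is a tree.

**Step 2: a core.** Let $\Omega$ be the set of points with nontrivial stabilizer in $\Gamma$. It has codimension at least $2$, because $\Gamma$ preserves orientation.

Choose a ray whose direction has rationally independent coordinates. It is dense modulo $\mathbb Z^d$. Its images under distinct elements of $F_0$ either have different directions or lie on distinct parallel lines. Start it sufficiently far out, at a rational point $z\notin\Omega$. It then has an open neighbourhood $Z$ of constant radius whose images $eZ$, $e\in F_0$, are disjoint.

Choose points $p_0,\dots,p_L$. For each contact $(i,\gamma)$ choose a polygonal arc from $p_0$ to $\gamma p_i$, and choose one more arc from $p_0$ to $z$. Since $d\ge3$, we can make these form an embedded graph in the manifold $(\mathbb R^d\setminus\Omega)/\Gamma$. Let $Y$ be the union of all $\Gamma$-images of the arcs.

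Take a $\Gamma$-invariant triangulation with $\Omega$ and $Y$ as subcomplexes, so fine that simplices meeting the ray lie in $Z$. Subdivide it barycentrically. Now each simplex meets $\Omega\cup Y$ in at most one face, and $\Gamma$ acts freely on simplices of dimensions $d$ and $d-1$.

Let $O$ be the set of points whose barycentric coordinates at vertices of $Y$ sum to at least $\frac12$. For a vertex $y$ of $Y$, let $O_y\subset O$ be the part where the coordinate at $y$ is the largest of these. Each $O_y$ is a ball, being a cone from $y$. Two of them meet in a $(d-1)$-ball if their vertices are adjacent in $Y$, and are disjoint otherwise.

Assign $F_i$ to $O_{p_i}$. Assign $F_0$ to $O_z$ and to the pieces at interior vertices of the chosen arcs. The resulting copies of pieces meet in the pattern of the tree of Step 1, subdivided and with pendant paths added. Their union $T_0$ is a ball.

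**Step 3: absorbing the remaining space.** Each $d$-simplex with $O$ removed has convex closure, which we call a *cell*. By density of the ray, we can choose orbit representatives $B_1,B_2,\dots$ of the cells inside simplices that meet the ray. There are finitely many. Choose them pairwise disjoint, and so far out that all $F_0B_l$ miss $T_0$. Assign $F_0$ to each.

We connect them to $O_z$ along cell walls, so that no tunnels are created. Let $\mathcal W$ be the union of the boundaries of the $d$-simplices meeting the ray, with $O$, $\Omega$ and all faces of dimension at most $d-3$ removed.

The set $\mathcal W$ is connected. Indeed, these simplices are connected through common facets. In each of them, every facet retains a nonempty convex part of its interior, and at most one $(d-2)$-face is removed completely.

Join $\partial O_z$ to each $B_l$ by a polygonal path in $\mathcal W$. Start the paths at distinct points away from the other core pieces, and put them in general position. Modulo $\Gamma$, they have no intersections if $d\ge4$. If $d=3$, they have finitely many transverse double points, all in the interiors of facets.

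In the union of these paths, delete the edges lying in some $\partial B_l$. Then keep only a spanning tree of the graph obtained by contracting $O_z$ and each $B_l$ to a point. This leaves a forest $\mathcal F\subset Z$. Each of its components meets each of $O_z,B_1,B_2,\dots$ in at most one point, and the incidences form a tree.

Remove a thin invariant regular neighbourhood of $\Gamma\mathcal F$ from all existing pieces. Since $\Gamma\mathcal F$ meets them only in their boundaries, they remain balls.

Divide this neighbourhood equivariantly into *tubes*, one for each component of each $\gamma\mathcal F$. Only the crossings for $d=3$ need attention. At a crossing, the neighbourhood is a small box with four arms, and the wall cuts the box into two halves. Give one half to one pair of opposite arms and the other half to the other pair. Every tube is then a ball. Assign $F_0$ to the tubes of $\mathcal F$.

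The pieces now tile $\mathbb R^d$, and $\Gamma$ permutes them freely. The tubes of $\mathcal F$ are disjoint and lie in $Z$. Each meets the trimmed $O_z$ or $B_l$ in a $(d-1)$-ball if its component met that piece. It misses the other $B_l$ and the other core pieces.

Because the sets $eZ$ are disjoint, the pieces of $T$ meet in disjoint $(d-1)$-balls, in the pattern of a tree. Hence $T$ is a ball.

### 5.3 Rigidity when d ≥ 3

Call two model pieces adjacent if they share a $(d-1)$-dimensional set. Number the $\Gamma$-orbits of ordered adjacent pairs $(P,P')$ by $j$. For each $j$, choose a point in a flat part of the common boundary. Choose these points outside $\Omega$ and in distinct orbits.

Near that point, transfer a thin simplex from $P$ to $P'$, and do so equivariantly. Its base is a copy of $\varepsilon\Delta_j$ in the wall, where $\Delta_j$ is a $(d-1)$-simplex with distinct edge lengths. Its apex is at a fixed small height above the chosen point. This makes a *pit* in $P$ and a *spike* on $P'$. The change is realized by an equivariant homeomorphism, so $T$ remains a ball.

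As $\varepsilon\to0$, the solid angle $\omega_j$ at the tip of spike $j$ is asymptotic to a constant times $\varepsilon^{d-1}$. All other solid angles of pieces stay above a positive constant. By scaling the $\Delta_j$ and taking $\varepsilon$ small, we arrange that:

* the $\omega_j$ are distinct, have ratios less than $2$, and are smaller than every other solid angle of a piece;
* the angles between pairs of edges at each tip are distinct.

Since $d\ge3$, the second condition means that the cone at a tip has no symmetry.

Cut any tiling by $T$ into pieces. At the bottom of a pit of type $j$, the other pieces present must have solid angles summing to $\omega_j$. So there is exactly one of them, and it presents the tip of spike $j$. Its cone equals the cone of the pit, so it is placed exactly as in the model.

The adjacency graph of the model is connected. One piece therefore forces an isometric image, under some $\psi$, of the whole model tiling. Hence $\psi^{-1}C\subset\Gamma$.

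All these choices involve finitely many rational points and can be made effectively. The direction of the ray can be taken algebraic. This proves Proposition 10. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** Apply Lemma 5 and Propositions 6, 8 and 10. Up to isometry, the tilings by $T$ are exactly the families $(cT)_{c\in C}$ with $C$ normal. For $d\ge3$ the group $\Gamma$ preserves orientation, so part 1 holds.

Given $x\in X$, the right inverses in Lemma 5 and (P3) give a solution $\kappa$. Together with $\kappa'\equiv1$ it defines $\mathcal T(x)$. This proves part 2.

Conversely, a normal set $C$ gives $\kappa$, and hence a network solution $y$. After applying an element of $K$, which preserves normality, we may assume that $y$ is standard. It then gives a point $x\in X$. These maps are local, and they recover $x$ from $\mathcal T(x)$.

To determine the symmetries, we first show that $T$ itself has none. Suppose $sT=T$, and replace one element $c=(a,\kappa(a))$ of $C$ by $cs$. The tiling is unchanged. By Proposition 10, the new set lies in $\Gamma$ and solves all the equations. Its image in $\Gamma/K$ is a translate of $D$ that differs from $D$ in finitely many points, so it equals $D$. Hence $s\in K$, and the new set is normal. All other pivots are unchanged, so $s\hat R=\hat R$. Now (P2) gives $s=1$.

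A symmetry $\psi$ of the tiling therefore satisfies $\psi C=C$. So $\psi$ lies in $\Gamma$ and stabilizes $D$, which gives $\psi\in\Lambda\rtimes K$. The corresponding element of $\Pi$ fixes $y$. By Lemma 5 it is a translation $v$, and $v$ is a period of $x$. ∎

**Proof of Corollary 2.** There is a nonempty SFT $X_2$ on $\mathbb Z^2$ in which no configuration has a nonzero period [Ro]. Let $X$ have one layer for each pair $i<j$ of coordinates. That layer obeys the rules of $X_2$ in directions $i,j$ and is constant in the other directions. Then $X$ is nonempty, and any period $v$ has $v_i=v_j=0$ for all $i<j$. Apply Theorem 1. ∎

**Proof of Corollary 3.** It is undecidable whether an SFT on $\mathbb Z^2$ is empty [Be]. By Theorem 1, $T$ tiles the plane exactly when $X$ is nonempty. Rescale $T$ so that its squares are unit squares. ∎

**Proof of Corollary 4.** Call a tiling computable if an algorithm lists the placements of its tiles to any requested precision. There is a nonempty SFT on $\mathbb Z^2$ with no computable configuration [My]. Extend it constantly in the other directions and apply Theorem 1.

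In any tiling, the relative placements lie in $\Gamma$ and so have integer entries. In a computable tiling they could be found exactly by rounding. After one fixed element of $\Gamma$ is applied, the local rule would then compute a configuration of $X$, a contradiction. ∎

## References

* [Be] R. Berger, The undecidability of the domino problem, *Mem. Amer. Math. Soc.* 66 (1966).
* [Bh] S. Bhattacharya, Periodicity and decidability of tilings of $\mathbb Z^2$, *Amer. J. Math.* 142 (2020).
* [CGGL] T. Coulbois, A. Gajardo, P. Guillon, V. Lutfalla, Aperiodic monotiles: from geometry to groups, arXiv:2409.15880.
* [DL] E. Demaine, S. Langerman, Tiling 3D space by (translates of) a single polycube is undecidable, arXiv:2610.12392.
* [F] F. Flicker, Matching rules for a three-dimensional strongly aperiodic monotile, arXiv:2609.23783.
* [GK] R. Greenfeld, M. Kolountzakis, Tiling, spectrality and aperiodicity of connected sets, preprint (2023).
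* [GS1] C. Goodman-Strauss, An aperiodic pair of tiles in $E^n$ for all $n\ge3$, *European J. Combin.* 20 (1999).
* [GS2] C. Goodman-Strauss, Notes on a strongly aperiodic monotile in $E^3$, arXiv:2609.24779.
* [GT1] R. Greenfeld, T. Tao, Undecidable translational tilings with only two tiles, or one nonabelian tile, *Discrete Comput. Geom.* 70 (2023).
* [GT2] R. Greenfeld, T. Tao, A counterexample to the periodic tiling conjecture, *Ann. of Math.* 200 (2024).
* [Ka] D. Kamenetsky, Towards strongly aperiodic monotiles in higher dimensions, arXiv:2610.00916.
* [Ki] Y. Kim, Undecidability of translational tiling with 2 polycubes, preprint (2025).
* [MR] C. Moore, J. M. Robson, Hard tiling problems with simple tiles, *Discrete Comput. Geom.* 26 (2001).
* [MU] MIT–ULB CompGeom Group, Undecidability of tiling with a tromino, preprint (2025).
* [My] D. Myers, Nonrecursive tilings of the plane II, *J. Symbolic Logic* 39 (1974).
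* [O] OpenAI, A translational tile with no fully periodic tiling in dimension three, preprint (2026), github.com/openai/math.
* [Ro] R. M. Robinson, Undecidability and nonperiodicity for tilings of the plane, *Invent. Math.* 12 (1971).
* [RS] C. Rourke, B. Sanderson, *Introduction to Piecewise-Linear Topology*, Springer, 1972.
* [Sc] T. Schaefer, The complexity of satisfiability problems, *STOC* 1978.
* [SMKG] D. Smith, J. S. Myers, C. Kaplan, C. Goodman-Strauss, An aperiodic monotile; A chiral aperiodic monotile, both in *Combinatorial Theory* 4 (2024).
* [St] J. Stade, Two tiling is undecidable, arXiv:2506.11628.
* [ST] J. Socolar, J. Taylor, An aperiodic hexagonal tile, *J. Combin. Theory Ser. A* 118 (2011); arXiv:1003.4279.
* [T] I. Tsiokos, A strongly aperiodic monotile in three dimensions, arXiv:2609.19214.
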